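\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1in]{geometry}
\usepackage[round,authoryear]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Bin}{Bin}

\title{\bf Clique Count Tests and the Limits of Nonparametric Two-Sample Inference Under Heterogeneity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two samples from a heterogeneous population may differ only in the proportions of their latent subpopulations. We ask when a composite null of this kind can be tested from far fewer observations than are needed to learn the distributions. For data on $k$ cells, we answer this for every closed hypothesis that depends only on the law of the likelihood ratio. With two samples, the number of observations required is of order $k^{1/2}$, or of order $k^{(2j-2)/(2j-1)}$ for an explicit integer $j\ge2$, or is $k^{1-o(1)}$. Every hypothesis with exponent below one says that the samples reweight a bounded number of non-overlapping subpopulations. With any number of samples, the exponent is below one if and only if the hypothesis is algebraic. For $K$ unknown non-overlapping subpopulations with bounded reweighting factors and sample sizes $n\ge m$, we construct a clique count test that is valid in finite samples and uses no clustering. It detects every departure of size $\eps$ once $m\gtrsim\eps^{-2}(k+k^2/n)^{1-1/(2K)}$, which is optimal. We also determine how the exponent changes when the subpopulations overlap.
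\end{abstract}

\section{Introduction}

Deciding whether two samples come from one population is among the oldest problems of nonparametric statistics. For multivariate data, a popular approach joins similar observations in a graph and counts the edges within and between the samples. The graph may be a spanning tree \citep{fr}, a nearest-neighbor graph \citep{henze} or a matching \citep{rosenbaum}. Modified counts improve power against scale changes and under sample size imbalance \citep{cf,ccs}.

A parallel literature studies the same problem on $k$ cells, where $k$ may far exceed the sample size. Learning a distribution then takes order $k$ observations, but testing equality takes only order $k^{2/3}$ \citep{batu,valiant,chan}. The optimal trade-off between unequal sample sizes is also known \citep{bv,dk}. This saving is fragile, since testing approximate equality takes order $k/\log k$ observations \citep{vv}. \citet{dkw} and \citet{cjkl} trace the transition for particular distances. \citet{akr} show that the saving persists for testing whether one sampled distribution is a mixture of two others, and that it disappears when a component is arbitrary. \citet{valiant} gives a canonical test for symmetric properties. To our knowledge, however, there is no explicit description of the hypotheses that enjoy a polynomial saving, or of the exponents that can occur.

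The question matters when the population is heterogeneous. \citet{bbm20,bbm23} introduced the composite null under which the two samples are mixtures of the same $K$ unknown components with possibly different weights. They re-calibrated nearest-neighbor and edge count statistics by clustering the baseline sample and resampling from the clusters. Their work leaves open how to obtain a test that is both valid and consistent against all departures, how much data such a test needs, and whether the subpopulations have to be found first. In this article we settle these questions for non-overlapping subpopulations, quantify the cost of overlap, and place both within a general classification.

\subsection{Motivating examples}

\noindent\textbf{Example 1: One baseline sample }-- In the application of \citet{bbm23}, a small sample of current players of an online game is compared with a large historical sample. A change in the shares of the existing kinds of player is harmless, while a new behavior is not. Coding each of the 16 recorded features at three levels gives about $4\times10^7$ cells, against a few thousand players. With most cells empty, one cannot learn which cells form a subpopulation without strong geometric assumptions. We would like a test that avoids this step.

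\medskip
\noindent\textbf{Example 2: Several baseline samples }-- Suppose now that baseline logs are available for several periods with different mixing weights. Under the null, all the distributions lie in one linear space of dimension $K$, however much the components overlap. This null looks more complicated than that of Example 1. We will see that its linear constraint is cheaper to test.

\subsection{Testing without learning and our contributions}

We consider all closed hypotheses that depend only on the joint law of the likelihood ratios. They include equality, bounds on any of the usual divergences, constraints on the ROC curve, and mixture nulls that do not restrict the shapes of the components. Our contributions are as follows.

\begin{itemize}
\item We find the exponent of every such two-sample hypothesis (Theorem \ref{thm:two}). The possible values are
\[
\tfrac12,\ \tfrac23,\ \tfrac45,\ \tfrac67,\ \tfrac89,\ \ldots,\ 1,
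\]
and below $1$ our bounds match up to constants. The only hypotheses with exponent below $1$ are heterogeneous nulls with boundedly many non-overlapping subpopulations.

\item For any number of samples, we show that a polynomial saving over learning is possible if and only if the hypothesis confines the likelihood ratios to a member of some family of algebraic sets of bounded degree (Theorem \ref{thm:alg}).

\item We determine the exponent for $K$ subpopulations as a function of their overlap (Theorem \ref{thm:overlap}). With more than $K$ samples, the linear constraint of Example 2 can be tested at the homogeneous rate $k^{2/3}$ under arbitrary overlap (Corollary \ref{cor:multi}).

\item For Example 1 with non-overlapping subpopulations, we give a test with finite-sample level control that is optimal jointly in $k$, the separation and both sample sizes (Theorem \ref{thm:sharp}). This was previously known for $K=1$.
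\end{itemize}

Several ingredients come from earlier work. Our lower bounds use moment matching \citep{rrss} and the heavy and light cells of \citet{batu} and \citet{dk}. Lemma \ref{lem:wish} is a version of the ``wishful thinking'' theorem of \citet{valiant}, who also exploited the invisibility of very light cells. Detecting the number of atoms of a law by a nonnegative polynomial is classical \citep{ks,lindsay}. Unbiased estimation of a polynomial within each cell was used for conditional independence by \citet{cdks}, where the exponent $6/7$ also appears. The main new step is Lemma \ref{lem:hide}. It shows that a small amount of mass, placed only at likelihood ratios already present under the null, can conceal any change that respects their low-degree polynomial equations.

\section{Nonparametric testing under heterogeneity}

Section \ref{sec:review} recalls what edge counts measure, Section \ref{sec:problem} defines the testing problems, and Section \ref{sec:class} classifies them. All proofs are in the supplement.

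We observe $r\ge2$ independent samples from distributions $p_1,\ldots,p_r$ on $[k]=\{1,\ldots,k\}$, where $r$ is fixed. In this section each sample has size $n$. We write $|\cdot|$ for the $\ell_1$ norm, $\cS$ for the probability simplex in $\mathbb R^r$, and $o=(1/r,\ldots,1/r)$ for its center. When $r=2$ we write $(p,q)$ for $(p_1,p_2)$ and identify $\cS$ with $[0,1]$ through the second coordinate.

\subsection{Edge counts and likelihood ratios -- a review}\label{sec:review}

Let $v_i=(p_1(i),\ldots,p_r(i))$, and let $\eta_i=v_i/|v_i|$ when $v_i\neq0$. Thus $\eta_i$ is the conditional law of the sample label in cell $i$. The \emph{type} of $(p_1,\ldots,p_r)$ is
\[
\nu=\frac1r\sum_i|v_i|\,\delta_{\eta_i}.
\]
This is the standard measure of \citet{blackwell}. It records exactly those features of the distributions that are preserved by sufficient transformations of the data.

For two continuous distributions the type is defined in the same way, and the normalized edge count converges to an affine function of its second moment, the Henze--Penrose divergence \citep{hp}. The second moment identifies the homogeneous null $\nu=\delta_{1/2}$. It cannot identify a heterogeneous null, because types with two atoms already attain all of its values. Proposition 1 of \citet{bbm23} gives a conservative cut-off for the weighted edge count. Its condition for power cannot be met under its boundedness assumption, since $\int(f_{\bm Y}-f_{\bm X})^2\le 2M_2<\eps^2$ in the notation of that paper. We therefore replace edges by cliques of $j$ observations from one cell, whose labels carry information on moments of order $j$.

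\subsection{The testing problems}\label{sec:problem}

Let $\cT$ be the set of finitely supported laws on $\cS$ with mean $o$, with the $1$-Wasserstein distance $W$. Every element of $\cT$ is a type. Let $\cT(V)$ denote the types supported in $V\subseteq\cS$. A \emph{hypothesis} is a nonempty, proper, closed subset $\cN$ of $\cT$. Let $n^*(\cN,k,\eps)$ be the least $n$ for which some test of
\begin{equation}\label{eq:problem}
H_0:\nu\in\cN\quad\text{versus}\quad H_1:W(\nu,\cN)\ge\eps
\end{equation}
has both error probabilities at most $1/3$, uniformly over distributions on $[k]$.

We also use a notion with no separation parameter. Call $\cN$ \emph{testable with exponent} $\gamma>0$ if there are tests using $n=\lceil k^\gamma\rceil$ with the following property. For each fixed $\nu\in\cT$, the probability of a wrong decision on whether $\nu\in\cN$ tends to zero as $k\to\infty$, uniformly over distributions on $[k]$ of type $\nu$. Let $\gamma(\cN)$ be the infimum of such exponents.

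The heterogeneous null of \citet{bbm23} has the form
\begin{equation}\label{eq:mix}
p=\sum_{a=1}^Kw_af_a,\qquad q=\sum_{a=1}^K\lambda_af_a,
\end{equation}
with unknown components and weights. Some restriction on the components is needed, as otherwise every pair satisfies \eqref{eq:mix} with $K=2$. Those authors assume unimodal components, and their bootstrap treats the components as disjoint clusters. We allow arbitrary shapes and instead control the \emph{overlap}
\[
1-\sum_i\max_a\frac{w_a+\lambda_a}{2}f_a(i),
\]
which is the Bayes error for identifying the subpopulation of a pooled observation from its cell. Equation \eqref{eq:mix} holds with zero overlap if and only if the type has at most $K$ atoms. We denote this hypothesis by $\mathcal H_K$.

\subsection{Classification of hypotheses}\label{sec:class}

Call $\cN$ \emph{algebraic} if, for some finite $D$,
\[
\cN=\bigcup_{V\in\mathcal V}\cT(V),
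\]
where each $V\in\mathcal V$ is the set of common zeros in $\cS$ of polynomials of degree at most $D$. The family $\mathcal V$ may be uncountable. The least such $D$ is the \emph{degree} of $\cN$.

\begin{theorem}\label{thm:alg}
Let $r\ge2$ and let $\cN$ be any hypothesis. If $\cN$ is algebraic of degree $D$, then
\[
1-\frac1D\le\gamma(\cN)\le1-\frac1{4D-1}.
\]
If $\cN$ is not algebraic, then $\gamma(\cN)=1$.
\end{theorem}

With two samples we can find the exponent exactly, and for the uniform problem \eqref{eq:problem}. The \emph{index} of a type is its number of atoms, with atoms in $(0,1)$ counted twice. This is twice the index of \citet{ks}. Call $\cN$ \emph{support-determined} if $\cT(\supp\nu)\subseteq\cN$ for every $\nu\in\cN$.

\begin{theorem}\label{thm:two}
Let $r=2$, let $\cN$ be any hypothesis, and let $j$ be the supremum of the indices of its members. For every sufficiently small fixed $\eps>0$, the following hold as $k\to\infty$.
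\begin{enumerate}
\item[(1)] If $\cN=\{\frac12\delta_0+\frac12\delta_1\}$, which says that $p$ and $q$ have disjoint supports, then $n^*(\cN,k,\eps)\asymp k^{1/2}$.
\item[(2)] If $\cN$ is any other support-determined hypothesis with $j<\infty$, then
\[
n^*(\cN,k,\eps)\asymp k^{(2j-2)/(2j-1)}.
\]
\item[(3)] In all remaining cases, $n^*(\cN,k,\eps)=k^{1-o(1)}$.
\end{enumerate}
\end{theorem}

A hypothesis in case (1) or (2) says that \eqref{eq:mix} holds with zero overlap and bounded $K$, possibly with a constraint on the set of factors $\lambda_a/w_a$. So heterogeneous nulls account for every polynomial saving in this class of two-sample problems.

Each $j\ge2$ occurs, as one sees by taking all types of index at most $j$. Equality has $j=2$ and exponent $2/3$. The hypothesis that $q$ is $p$ conditioned on an unknown event has $j=3$ and exponent $4/5$. The hypothesis $\mathcal H_K$ has $j=2K$ and exponent $(4K-2)/(4K-1)$. Case (3) includes nontrivial positive bounds on the Henze--Penrose divergence, the bound $q\le 2p$, and any single type with three or more atoms.

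The next result describes the passage from case (2) to case (3) as overlap is introduced.

\begin{theorem}\label{thm:overlap}
Fix $K\ge2$, $\beta>0$ and a sufficiently small $\eps>0$. The number of observations needed to test that \eqref{eq:mix} holds with overlap at most $k^{-\beta}$, against $W(\nu,\mathcal H_K)\ge\eps$, is $k^{\gamma+o(1)}$, where
\[
\gamma=\max\left\{\frac{4K-2}{4K-1},\ 1-\frac{\beta}{2K-1}\right\}.
\]
\end{theorem}

Thus overlap leaves the exponent unchanged exactly when $\beta\ge(2K-1)/(4K-1)$. Additional samples change the picture. Let $\mathcal M_K$ be the hypothesis that $p_1,\ldots,p_r$ are mixtures of $K$ common components with arbitrary overlap. Let $\mathcal L_K\supseteq\mathcal M_K$ be the hypothesis that they span a space of dimension at most $K$.

\begin{corollary}\label{cor:multi}
Let $2\le K<r$ and let $\eps>0$ be sufficiently small. Then $n^*(\mathcal L_K,k,\eps)\asymp k^{2/3}$. Moreover $\mathcal M_2=\mathcal L_2$, whereas $n^*(\mathcal M_K,k,\eps)=k^{1-o(1)}$ for $K\ge3$.
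\end{corollary}

In Example 2, a departure that adds a linear dimension can therefore be detected at the homogeneous rate for every fixed $K$. Checking that the components can be chosen nonnegative is nearly as hard as learning.

\section{Calibration of clique counts under sample size imbalance}

We now take $r=2$, a baseline sample of size $n$ from $p$, and a sample of size $m\le n$ from $q$. Fix $L\in(0,1)$. Let $\mathcal F_K(p)$ be the set of distributions of the form $q(i)=g(i)p(i)$, where $g$ takes at most $K$ values, all in $[0,1/L]$. This set contains every $q$ satisfying \eqref{eq:mix} with zero overlap and baseline weights at least $L$, the condition on weights used by \citet{bbm23}.

The test avoids clustering by using a product with one factor for each subpopulation. The product has mean zero as soon as one factor is correctly centered, and we need not know which. Put
\[
B=\frac{m}{m+Ln},\qquad b=1+\frac nk,\qquad \omega(x)=\left(1+\frac1{B(x+b)}\right)^K,\qquad \Lambda=3\log\frac{4k}\alpha .
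\]
Define the score $s_{\ell,c}(y)=\P(Z<y)-\P(Z>y)$, where $Z\sim\Bin(\ell,c)$.

\begin{algo}[Level $\alpha$ weighted clique count test]\label{algo}\leavevmode
\begin{enumerate}
\item Keep the first $\Poi(n/2)$ observations of the baseline sample and, independently, the first $\Poi(m/2)$ of the second sample. If either sample runs out, accept.
\item Let $N_i$ be the number of kept observations in cell $i$, and $Y_i$ the number of these from the second sample. Choose at random $2K$ disjoint blocks of $\ell_i=\lfloor N_i/(2K)\rfloor$ observations in the cell. Let $Y_{i,1},\ldots,Y_{i,2K}$ count the second-sample observations in the blocks.
\item For $\bm c\in[0,B]^K$, compute
\[
T(\bm c)=\sum_{i=1}^k\omega(N_i)\prod_{a=1}^Ks_{\ell_i,c_a}(Y_{i,2a-1})\,s_{\ell_i,c_a}(Y_{i,2a}).
\]
Call $\bm c$ \emph{admissible} if $\min_a|Y_i-c_aN_i|\le\Lambda\sqrt{1+BN_i}$ for all $i$.
\item Let $H=\#\{i:N_i\ge2K\}$. Accept if some admissible $\bm c$ has $T(\bm c)\le2^K\sqrt{2H/\alpha}$. Otherwise reject.
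\end{enumerate}
\end{algo}

\begin{theorem}\label{thm:sharp}
Let $K\ge2$, $L\in(0,1)$, $\alpha\in(0,1)$ and $n\ge m$, and set
\[
m^*=\eps^{-2}\left(k+\frac{k^2}n\right)^{1-1/(2K)}.
\]
\begin{enumerate}
\item[(1)] If $q\in\mathcal F_K(p)$, then Algorithm \ref{algo} rejects with probability at most $\alpha$.
\item[(2)] There is $C_0=C_0(K,L,\alpha)$ such that it rejects with probability at least $1-\alpha$ whenever $m\ge C_0m^*$ and $q$ is at $\ell_1$ distance at least $\eps$ from $\mathcal F_K(p)$.
\item[(3)] There are $c_0,\eps_0,k_0>0$, depending only on $K$ and $L$, with the following property. If $k\ge k_0$, $\eps\le\eps_0$ and $m\le c_0m^*$, then the two maximal error probabilities of any test for this problem sum to at least $0.9$.
\end{enumerate}
\end{theorem}

For $K=1$ the formula for $m^*$ is the trade-off of \citet{bv} and \citet{dk}. For $n=m$ the theorem gives the sample size
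\[
n\asymp k^{(4K-2)/(4K-1)}\eps^{-4K/(4K-1)}+k^{1-1/(2K)}\eps^{-2}.
\]
A larger baseline sample helps until $n\asymp k$, and beyond that improves only constants.

\subsection{Implementation}

The algorithm searches over $K$ real numbers, whatever the dimension of the data. It needs only an upper bound on the number of subpopulations, and it does not use $\eps$.

On a general sample space it is applied to the cells of a partition. Define $\mathcal F_K(F_{\bm X})$ as the set of laws whose density with respect to $F_{\bm X}$ takes at most $K$ values, all in $[0,1/L]$. The level is guaranteed as soon as this density is constant on each cell. This is so, for instance, when the cells have diameter smaller than the gaps between subpopulations. Power requires no regularity.

\begin{corollary}\label{cor:cons}
Let $m\to\infty$ with $n\ge m$. Apply Algorithm \ref{algo} to nested partitions that have at most $m$ cells and together generate the $\sigma$-field. Then the power tends to one for every fixed $F_{\bm Y}\notin\mathcal F_K(F_{\bm X})$.
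\end{corollary}

\section{Discussion}

Heterogeneity can be tested without finding the subpopulations. With two samples and no overlap, each additional subpopulation raises the size of the relevant cliques by two, and this fixes the cost. More generally, a hypothesis on likelihood ratios is polynomially cheaper to test than to learn exactly when it is given by equations of bounded degree.

Our results have three limitations. First, they treat the cells as unstructured. Shape constraints such as unimodality lie outside the classification and may permit smaller samples. Second, for $r\ge3$ Theorem \ref{thm:alg} determines $1-\gamma(\cN)$ only within a factor of four, and its tests control the level at each fixed type. Lemma \ref{lem:compact} gives uniform control for compact families of equations. Third, the cut-off in Algorithm \ref{algo} comes from Chebyshev's inequality and is conservative. We have not studied its numerical performance.

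\begin{thebibliography}{99}\small
\bibitem[Aliakbarpour et~al.(2019)]{akr} M.~Aliakbarpour, R.~Kumar and R.~Rubinfeld. Testing mixtures of discrete distributions. \emph{COLT}, 2019.
\bibitem[Banerjee et~al.(2020)]{bbm20} T.~Banerjee, B.~B. Bhattacharya and G.~Mukherjee. A nearest-neighbor based nonparametric test for viral remodeling in heterogeneous single-cell proteomic data. \emph{Ann. Appl. Stat.}, 14, 2020.
\bibitem[Banerjee et~al.(2023)]{bbm23} T.~Banerjee, B.~B. Bhattacharya and G.~Mukherjee. Bootstrapped edge count tests for nonparametric two-sample inference under heterogeneity. arXiv:2304.13848, 2023.
\bibitem[Batu et~al.(2013)]{batu} T.~Batu, L.~Fortnow, R.~Rubinfeld, W.~D. Smith and P.~White. Testing closeness of discrete distributions. \emph{J. ACM}, 60, 2013.
\bibitem[Bhattacharya and Valiant(2015)]{bv} B.~B. Bhattacharya and G.~Valiant. Testing closeness with unequal sized samples. \emph{NIPS}, 2015.
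\bibitem[Blackwell(1951)]{blackwell} D.~Blackwell. Comparison of experiments. \emph{Proc. Second Berkeley Symposium}, 1951.
\bibitem[Bochnak et~al.(1998)]{bcr} J.~Bochnak, M.~Coste and M.-F. Roy. \emph{Real Algebraic Geometry}. Springer, 1998.
\bibitem[Canonne et~al.(2018)]{cdks} C.~L. Canonne, I.~Diakonikolas, D.~M. Kane and A.~Stewart. Testing conditional independence of discrete distributions. \emph{STOC}, 2018.
\bibitem[Canonne et~al.(2022)]{cjkl} C.~L. Canonne, A.~Jain, G.~Kamath and J.~Li. The price of tolerance in distribution testing. \emph{COLT}, 2022.
\bibitem[Chan et~al.(2014)]{chan} S.-O. Chan, I.~Diakonikolas, G.~Valiant and P.~Valiant. Optimal algorithms for testing closeness of discrete distributions. \emph{SODA}, 2014.
\bibitem[Chen et~al.(2018)]{ccs} H.~Chen, X.~Chen and Y.~Su. A weighted edge-count two-sample test for multivariate and object data. \emph{J. Amer. Statist. Assoc.}, 113, 2018.
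\bibitem[Chen and Friedman(2017)]{cf} H.~Chen and J.~H. Friedman. A new graph-based two-sample test for multivariate and object data. \emph{J. Amer. Statist. Assoc.}, 112, 2017.
\bibitem[Daskalakis et~al.(2018)]{dkw} C.~Daskalakis, G.~Kamath and J.~Wright. Which distribution distances are sublinearly testable? \emph{SODA}, 2018.
\bibitem[Diakonikolas and Kane(2016)]{dk} I.~Diakonikolas and D.~M. Kane. A new approach for testing properties of discrete distributions. \emph{FOCS}, 2016.
\bibitem[Friedman and Rafsky(1979)]{fr} J.~H. Friedman and L.~C. Rafsky. Multivariate generalizations of the Wald--Wolfowitz and Smirnov two-sample tests. \emph{Ann. Statist.}, 7, 1979.
\bibitem[Henze(1988)]{henze} N.~Henze. A multivariate two-sample test based on the number of nearest neighbor type coincidences. \emph{Ann. Statist.}, 16, 1988.
\bibitem[Henze and Penrose(1999)]{hp} N.~Henze and M.~D. Penrose. On the multivariate runs test. \emph{Ann. Statist.}, 27, 1999.
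\bibitem[Karlin and Studden(1966)]{ks} S.~Karlin and W.~J. Studden. \emph{Tchebycheff Systems}. Interscience, 1966.
\bibitem[Lindsay(1989)]{lindsay} B.~G. Lindsay. Moment matrices: applications in mixtures. \emph{Ann. Statist.}, 17, 1989.
\bibitem[Raskhodnikova et~al.(2009)]{rrss} S.~Raskhodnikova, D.~Ron, A.~Shpilka and A.~Smith. Strong lower bounds for approximating distribution support size and the distinct elements problem. \emph{SIAM J. Comput.}, 39, 2009.
\bibitem[Roos(1999)]{roos} B.~Roos. On the rate of multivariate Poisson convergence. \emph{J. Multivariate Anal.}, 69, 1999.
\bibitem[Rosenbaum(2005)]{rosenbaum} P.~R. Rosenbaum. An exact distribution-free test comparing two multivariate distributions based on adjacency. \emph{J. R. Stat. Soc. B}, 67, 2005.
\bibitem[Valiant and Valiant(2011)]{vv} G.~Valiant and P.~Valiant. The power of linear estimators. \emph{FOCS}, 2011.
\bibitem[Valiant(2011)]{valiant} P.~Valiant. Testing symmetric properties of distributions. \emph{SIAM J. Comput.}, 40, 2011.
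\bibitem[van der Vaart and Wellner(1996)]{vw} A.~W. van der Vaart and J.~A. Wellner. \emph{Weak Convergence and Empirical Processes}. Springer, 1996.
\end{thebibliography}

\newpage
\begin{center}{\large\bf SUPPLEMENTARY MATERIAL}\end{center}
\appendix

Sections \ref{app:lower} and \ref{app:upper} develop general lower and upper bounds. Section \ref{app:class} combines them to prove the results of Section \ref{sec:class}. Section \ref{app:sharp} proves Theorem \ref{thm:sharp} and Corollary \ref{cor:cons}.

\section{Indistinguishable types}\label{app:lower}

For a finitely supported signed measure $\xi$ on $[0,\infty)^r\setminus\{0\}$, let $\bar\xi=\int|u|\,\delta_{u/|u|}\,d\xi(u)$. Its moments of order $d$ are the integrals $\int u^z\,d\xi$ over multi-indices $z$ with $|z|=d$. A \emph{design} is a positive measure $\xi=\sum_la_l\delta_{u_l}$ of this kind with $\int u\,d\xi=o$. Every type is itself a design.

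The \emph{realization of $\xi$ at scale $M$} has, for each $l$, exactly $\lceil a_lM\rceil$ cells with vector $v=ra_lu_l/\lceil a_lM\rceil$. It is an $r$-tuple of probability distributions whose type is exactly $\bar\xi$. We pad realizations with empty cells to a common size $k$ and relabel the cells uniformly at random. Two sequences of realizations are \emph{indistinguishable} if, for all large $n$, every test between them with $n$ observations per sample has error probabilities summing to at least $0.9$.

\begin{lemma}\label{lem:wish}
Fix $J\ge1$ and $R$, and let $n\to\infty$. Let $\xi_0,\xi_1$ be designs, possibly depending on $n$, with at most $R$ atoms, all of norm at most $R$. Suppose their moments of orders $1,\ldots,J$ agree, and realize both at scale $M=M_n$.
\begin{enumerate}
\item[(a)] If $n(n/M)^J\to0$, the realizations are indistinguishable.
\item[(b)] Fix $w\in(0,1)$ and a type $\nu_*$ with an atom in $(0,1)^r$. Mix each realization, in proportions $1-w$ and $w$, with the realization of $\nu_*$ at scale $n/\kappa$ on separate cells. If $\kappa>0$ is a small enough constant and $\sqrt n(n/M)^J\to0$, the two mixtures are indistinguishable.
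\end{enumerate}
\end{lemma}

\begin{proof}
Give each sample an independent $\Poi(2n)$ size, which exceeds $n$ with probability tending to one. The cells then have independent Poisson count vectors with means $t_i=2nv_i$. For $z\neq0$, let $F_z$ be the number of cells with count vector $z$. After random relabeling, $(F_z)$ is sufficient. Under hypothesis $h\in\{0,1\}$ its mean is
\[
\Phi_h(z)=\sum_i\pi_{iz},\qquad \pi_{iz}=e^{-|t_i|}t_i^z/z!.
\]
We use the following theorem of \citet{roos}. If independent items $i$ fall in categories $z$ with probabilities $\pi_{iz}$, the category counts are within total variation distance $C\sum_z(\sum_i\pi_{iz}^2/\sum_i\pi_{iz})$ of independent Poisson variables with the same means, where $C$ is absolute. It extends to countably many categories by taking limits. Here the bound is at most
\[
C\sum_{z\ne0}\max_i\pi_{iz}\le C\left(e^{r\max_i|t_i|}-1\right).
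\]
The cells of $\xi_h$ have $|t_i|\le\zeta:=2rRn/M\to0$, and the added cells in (b) have $|t_i|\le2r\kappa$. So the error is eventually below $0.01$, and it remains to compare two product Poisson laws.

Let $m_h(z)=\sum_it_i^z$, summed over the cells of $\xi_h$. For $x>0$ and $d\ge1$,
\[
0\le x-\lceil x\rceil(x/\lceil x\rceil)^d\le d-1.
\]
Taking $x=a_lM$ and using the matching moments gives $|m_0(z)-m_1(z)|=O(\zeta^2)$ for $1\le|z|\le J$. For $|z|>J$ we have $m_h(z)\le\zeta^J\sum_i|t_i|\le2rn\zeta^J$. All these differences are therefore bounded by some $A=O(\zeta^2+n\zeta^J)$. Expanding $e^{-|t_i|}$ yields
\[
|\Phi_0(z)-\Phi_1(z)|\le\frac1{z!}\sum_{z'}\frac{|m_0(z+z')-m_1(z+z')|}{z'!}\le\frac{e^rA}{z!}.
\]
In (a), the total variation distance between the Poisson laws is at most $\sum_z|\Phi_0(z)-\Phi_1(z)|\le e^{2r}A\to0$.

In (b), the interior atom of $\nu_*$ supplies order $n$ cells with $t_i$ in a fixed compact subset of $(0,\infty)^r$. Hence $\Phi_0(z)\ge nc^{|z|}/z!$ for some $c>0$. The squared Hellinger distance between the Poisson laws is then at most
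\[
\sum_z\frac{(\Phi_0(z)-\Phi_1(z))^2}{\Phi_0(z)}\le e^{2r+r/c}\frac{A^2}n\to0. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:hide}
Let $\nu_0,\nu_1\in\cT$ and $J\ge1$. Suppose that
\begin{equation}\label{eq:sub}
\int P\,d\nu_1=0\quad\text{for every polynomial $P$ of degree at most $J$ that vanishes on $\supp\nu_0$.}
\end{equation}
Fix $\theta\in(0,1)$ and put $\nu_\theta=(1-\theta)\nu_0+\theta\nu_1$. If $n=o(k^{J/(J+1)})$, then for large $k$ every test of type $\nu_0$ against type $\nu_\theta$ on $[k]$ has maximal error probabilities summing to at least $0.9$. If $\nu_0$ has an atom in $(0,1)^r$, the same holds for $n=o(k^{2J/(2J+1)})$.
\end{lemma}

\begin{proof}
Increasing $n$ if necessary, assume $n\to\infty$. By \eqref{eq:sub} and linear duality, there is a signed measure $\sigma$ on $\supp\nu_0$ that has the same moments as $\nu_1-\nu_0$ up to order $J$. Write $\sigma^{(t)}$ for the image of a measure $\sigma$ under $x\mapsto tx$. Given $\delta\in(0,1)$, solve the Vandermonde system
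\begin{equation}\label{eq:vdm}
\sum_{l=1}^Ja_l\,l=0,\qquad\sum_{l=1}^Ja_l\,l^d=\delta^{d-1}\quad(2\le d\le J).
\end{equation}
Its solution satisfies $a_l=O(\delta)$.

Let $\psi=\sum_la_l\sigma^{(l)}$, with positive and negative parts $\psi^+$ and $\psi^-$. Then $\psi$ has the same moments of orders $1,\ldots,J$ as $\delta^{-1}(\nu_1-\nu_0)^{(\delta)}$. In order one both vanish, because all types have mean $o$. Also $\bar\psi=(\sum_la_ll)\sigma=0$. Hence $\overline{\psi^+}=\overline{\psi^-}=:\pi$, and $\pi$ is a measure of mass $O(\delta)$ on $\supp\sigma$.

Fix $\delta$ so small that $\rho=(1-\theta)\nu_0-\theta\pi$ is nonnegative, and set
\begin{equation}\label{eq:designs}
\xi_0=\theta\bigl(\delta^{-1}\nu_0^{(\delta)}+\psi^+\bigr)+\rho,\qquad
\xi_1=\theta\bigl(\delta^{-1}\nu_1^{(\delta)}+\psi^-\bigr)+\rho .
\end{equation}
Then $\bar\xi_0=\nu_0$ and $\bar\xi_1=\nu_\theta$, so both are designs. Their moments of orders $1,\ldots,J$ agree. For a small constant $c$, their realizations at scale $M=ck$ use at most $k/2$ cells. Lemma \ref{lem:wish}(a) gives the first claim.

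For the second, use $\sqrt\theta$ in place of $\theta$, and apply Lemma \ref{lem:wish}(b) with $\nu_*=\nu_0$ and $w=1-\sqrt\theta$. This adds $O(n)=o(k)$ cells, and the resulting types are again $\nu_0$ and $\nu_\theta$.
\end{proof}

Condition \eqref{eq:sub} always holds for $J=1$, since all types have the same mean.

\section{Clique count statistics}\label{app:upper}

Fix $j\ge2$. Every polynomial of degree at most $j$ can be written on $\cS$ as $P(x)=\langle\tilde P,x^{\otimes j}\rangle$ with a unique symmetric tensor $\tilde P$. Call $P$ a \emph{certificate} if $P\ge0$ on $\cS$ and $\|\tilde P\|_2\le1$. Certificates are bounded by $1$ and are $j$-Lipschitz on $\cS$.

Keep an independent $\Poi(n/2)$ number of observations from each sample, and accept if a sample runs out. This can only lower the level, and it lowers the power by $o(1)$, so we analyze the untruncated Poisson model. The cell totals $N_i\sim\Poi(t_i)$ are independent, where now $t_i=n|v_i|/2$. In random order, the labels in cell $i$ are i.i.d.\ with law $\eta_i$.

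Cut cell $i$ into $Q_i=\lfloor N_i/j\rfloor$ disjoint ordered cliques of size $j$. Let the tensor $\hat R$ count all cliques by their sequence of labels. For a family $\cP$ of certificates, define
\[
T_{\cP}=\inf_{P\in\cP}\langle\tilde P,\hat R\rangle .
\]

\begin{lemma}\label{lem:clique}
(a) If $\int P\,d\nu\le\tau$ for some $P\in\cP$, then for all $\alpha\in(0,1)$,
\[
\P\left(T_{\cP}>\sqrt{2rn/\alpha}+2rn\tau/\alpha\right)\le\alpha.
\]
(b) For each $\delta>0$ there is $c>0$ with the following property. If $\int P\,d\nu\ge\delta$ for all $P\in\cP$, $n\le k$ and $n^j/k^{j-1}\to\infty$, then uniformly over such distributions and over $\alpha$,
\[
\P\left(T_{\cP}\ge c\,n^j/k^{j-1}-\sqrt{2rn/\alpha}\right)\ge1-\alpha/2-o(1).
\]
\end{lemma}

\begin{proof}
Given the totals, the cliques are independent and $\hat R$ has mean $R=\sum_iQ_i\eta_i^{\otimes j}$. So $\E\|\hat R-R\|_2^2\le\E\sum_iQ_i\le rn$. With probability at least $1-\alpha/2$, every certificate therefore satisfies
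\[
\Bigl|\langle\tilde P,\hat R\rangle-\sum_iQ_iP(\eta_i)\Bigr|\le\sqrt{2rn/\alpha}.
\]
Part (a) follows from Markov's inequality and $\E\sum_iQ_iP(\eta_i)\le rn\int P\,d\nu$.

For (b), partition $\cS$ into a fixed number $A$ of sets of diameter at most $\delta/(4j)$. Call such a set $E$ large if $\nu(E)\ge\delta/(2A)$. Each $P\in\cP$ has $\nu(P\ge\delta/2)\ge\delta/2$, so $P\ge\delta/4$ on some large set. Treating $t_i<1$ and $t_i\ge1$ separately, we have $\E Q_i\asymp\min(t_i,t_i^j)$ and $\operatorname{Var}Q_i\lesssim\E Q_i$. A large set has $\sum_{\eta_i\in E}t_i\gtrsim n$, so H\"older's inequality gives $\sum_{\eta_i\in E}\E Q_i\gtrsim n^j/k^{j-1}$. By Chebyshev's inequality, with probability tending to one every large set receives at least half its expected number of cliques. This proves (b).
\end{proof}

\begin{lemma}\label{lem:compact}
Let $\cP$ be a compact family of certificates, and suppose the hypothesis $\cN$ equals $\bigcup_{P\in\cP}\cT(\{P=0\})$. For every $\eps>0$ there is $\delta>0$ such that $W(\nu,\cN)\ge\eps$ implies $\inf_{P\in\cP}\int P\,d\nu\ge\delta$. Consequently $n^*(\cN,k,\eps)=O(k^{(2j-2)/(2j-1)})$.
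\end{lemma}

\begin{proof}
Suppose $\int P_l\,d\nu_l\to0$ with $P_l\in\cP$ and $W(\nu_l,\cN)\ge\eps$. Along a subsequence, $P_l\to P\in\cP$ and $\nu_l$ converges to a law $\nu$ on $\{P=0\}$ with mean $o$. Partition $\{P=0\}$ into small Borel pieces. On each piece, replace $\nu$ by a finitely supported measure on that piece with the same mass and mean. This shows that $\nu$ is a limit of members of $\cN$, a contradiction. The last claim follows from Lemma \ref{lem:clique} with $\tau=0$, since $n^j/k^{j-1}$ is a large multiple of $\sqrt n$ when $n$ is a large multiple of $k^{(2j-2)/(2j-1)}$.
\end{proof}

We also need the plug-in bound. If $h$ is $1$-Lipschitz on $\cS$ with $h(o)=0$, then $v\mapsto|v|h(v/|v|)$ is $4$-Lipschitz. By Kantorovich duality, the type $\hat\nu$ of the empirical distributions satisfies
\begin{equation}\label{eq:plugin}
\E W(\hat\nu,\nu)\le\frac4r\sum_{a=1}^r\E|\hat p_a-p_a|\le4\sqrt{k/n}.
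\end{equation}
Thresholding $W(\hat\nu,\cN)$ gives $n^*(\cN,k,\eps)=O(k)$ and $\gamma(\cN)\le1$ for every hypothesis.

\section{Proofs of the results in Section \ref{sec:class}}\label{app:class}

For $S\subseteq\cS$, let $Z_J(S)$ be the set of common zeros in $\cS$ of all polynomials of degree at most $J$ that vanish on $S$.

\subsection{Proof of Theorem \ref{thm:alg}}

Suppose $\gamma(\cN)<J/(J+1)$. Let $\nu_0\in\cN$ and $\nu_1\in\cT(Z_J(\supp\nu_0))$. Then \eqref{eq:sub} holds, and Lemma \ref{lem:hide} forces $\nu_\theta\in\cN$ for all $\theta<1$. Since $\cN$ is closed, $\nu_1\in\cN$. Therefore
\[
\cN=\bigcup_{\nu_0\in\cN}\cT(Z_J(\supp\nu_0)),
\]
and $\cN$ is algebraic of degree at most $J$. This proves the lower bound $1-1/D$. With \eqref{eq:plugin}, it also shows that $\gamma(\cN)=1$ when $\cN$ is not algebraic.

Now let $\cN$ be algebraic of degree $D$, and put $j=2D$. Let $\cP_l$ be the set of certificates $P$ such that
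\[
\int P\,d\nu'\ge\bigl(W(\nu',\cN)/3\bigr)^l\quad\text{for all }\nu'\in\cT.
\]
As $W\le2$, these families increase with $l$. We claim that for every $\nu\in\cN$ there are $l$ and $P\in\cP_l$ with $\int P\,d\nu=0$.

Let $S=\supp\nu$ and $V=Z_D(S)$. Then $\cT(V)\subseteq\cN$, and $V$ lies in the affine hull of $S$. Take a basis of the polynomials of degree at most $D$ that vanish on $S$, and scale the sum of their squares to a certificate $P$. Its zero set is $V$. The \L ojasiewicz inequality \citep[Corollary 2.6.7]{bcr} gives $C$ and $a\ge1$ with $\dist(x,V)^a\le CP(x)$ on $\cS$. By Jensen's inequality, any $\nu'\in\cT$ has
\[
d:=\int\dist(x,V)\,d\nu'\le\Bigl(C\int P\,d\nu'\Bigr)^{1/a}.
\]
Move each atom of $\nu'$ to a nearest point of $V$. The new mean lies in the affine hull of $S$, within distance $d$ of $o$. The point $o$ lies in the relative interior of the convex hull of $S$, because $\nu$ has mean $o$ and support $S$. So we can restore the mean by mixing in a law on $S$ with weight $O(d)$. The result belongs to $\cT(V)$, and hence $W(\nu',\cN)=O(d)$ uniformly in $\nu'$. This proves the claim.

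Take $(4D-2)/(4D-1)<\gamma<1$ and $n=\lceil k^\gamma\rceil$. Reject when $T_{\cP_l}>\sqrt n\log n$. For each fixed $l$, Lemma \ref{lem:clique}(b) with $\alpha=1/\log n$ shows that the power tends to one uniformly over $\{W(\nu,\cN)\ge1/l\}$. This remains true if $l=l_k\to\infty$ slowly enough. Every fixed $\nu\notin\cN$ eventually lies in that set. For every fixed $\nu\in\cN$, the claim and Lemma \ref{lem:clique}(a) show that the rejection probability tends to zero, uniformly over distributions of type $\nu$. \qed

\subsection{Proof of Theorem \ref{thm:two}}

\emph{Case (1).} The lower bound is Lemma \ref{lem:hide} with $J=1$. For the upper bound, use the Poisson model and reject if some cell contains both labels. This never happens under the null. Rounding each $\eta_i$ to the nearer endpoint and then restoring the mean shows that $W(\nu,\cN)\le2\sum_i\min(p(i),q(i))$. With $x_i=n\min(p(i),q(i))/2$, the acceptance probability under the alternative is at most
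\[
\prod_i\bigl\{1-(1-e^{-x_i})^2\bigr\}\le\exp\Bigl\{-c\sum_i\min(x_i,x_i^2)\Bigr\}\le\exp\bigl\{-c'\min(n\eps,n^2\eps^2/k)\bigr\}.
\]

\emph{Case (2), upper bound.} For each $S$ that is the support of a member of $\cN$, define on $[0,1]$ the polynomial
\[
P_S(x)=\prod_{c\in S\cap(0,1)}(x-c)^2\prod_{c\in S\cap\{0,1\}}|x-c| .
\]
It is nonnegative, has degree at most $j$, and has bounded coefficients. Let $\cP$ be the closure of this family, scaled by a constant so that it consists of certificates. By Lemma \ref{lem:compact}, it suffices to check that $\cT(\{P=0\})\subseteq\cN$ for each $P\in\cP$.

Passing to a subsequence along which the roots converge, we see that $S=\{P=0\}$ is a Hausdorff limit of supports $S_l$ of types $\nu_l\in\cN$. If $S$ has points on both sides of $1/2$, every member of $\cT(S)$ is a limit of members of $\cT(S_l)\subseteq\cN$. Otherwise $\cT(S)\subseteq\{\delta_{1/2}\}$, and the mean constraint forces $\nu_l\to\delta_{1/2}$. In both cases $\cT(S)\subseteq\cN$, since $\cN$ is closed.

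\emph{Case (2), lower bound.} Choose $\nu_0\in\cN$ of index $j$ with an interior atom. This is automatic for $j\ge3$. For $j=2$ we have $\delta_{1/2}\in\cN$, because case (1) is excluded.

A nonzero polynomial that is nonnegative on $[0,1]$ and vanishes on $\supp\nu_0$ has at least $j$ roots, counted with multiplicity. By the supporting hyperplane theorem, the first $j-1$ moments of $\nu_0$ thus form an interior point of the set of moment vectors of laws on $[0,1]$. So some $\nu_1\in\cT$ with more than $j$ atoms shares these moments. Indeed, we may give a small weight to any law with $j+1$ atoms and represent the remaining moments by a finitely supported measure. Then \eqref{eq:sub} holds with $J=j-1$, and $\nu_{1/2}\notin\cN$. For $\eps\le W(\nu_{1/2},\cN)$, Lemma \ref{lem:hide} rules out $n=o(k^{(2j-2)/(2j-1)})$ along any subsequence.

\emph{Case (3).} If $\cN$ is not support-determined, take $\nu_0\in\cN$ and $\nu_1\notin\cN$ with $\supp\nu_1\subseteq\supp\nu_0$. If $j=\infty$, fix any $\nu_1\notin\cN$ and, for each $J$, take $\nu_0\in\cN$ with more than $J$ atoms. Either way \eqref{eq:sub} can be met for every $J$ with the same $\nu_1$. Put $\eps_0=W(\nu_1,\cN)/2$ and $\theta=1-\eps_0/2$, so that $W(\nu_\theta,\cN)\ge\eps_0$. For $\eps\le\eps_0$, Lemma \ref{lem:hide} gives $n^*\gtrsim k^{J/(J+1)}$ for every $J$. The upper bound is \eqref{eq:plugin}. \qed

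\subsection{Proof of Theorem \ref{thm:overlap}}

Write $\tau=k^{-\beta}$. Under \eqref{eq:mix}, $\eta_i$ is the average of the numbers $c_a=\lambda_a/(w_a+\lambda_a)$ with respect to the posterior law of the subpopulation in cell $i$. Under the null we thus have
\[
\int\prod_a(x-c_a)^2\,d\nu\le\int\min_a|x-c_a|\,d\nu\le\tau .
\]
Apply Lemmas \ref{lem:clique} and \ref{lem:compact} to these polynomials, suitably scaled, with $\bm c\in[0,1]^K$ and $j=2K$. The test succeeds once $n^{2K}/k^{2K-1}\ge C(\sqrt n+n\tau)$. This gives the upper bound $O(k^{(4K-2)/(4K-1)}+k\tau^{1/(2K-1)})$.

The first term is necessary by Theorem \ref{thm:two}. For the second we may assume $\beta<2K-1$. Take $\nu_0$ with exactly $K$ atoms, all interior. As in case (2) above, take $\nu_1$ with more than $K$ atoms and the same first $2K-1$ moments. Fix $J\ge2K$ and $J+1$ points between the two extreme atoms of $\nu_0$. Let $\sigma$ be the signed measure on these points whose moments up to order $J$ are those of $\nu_1-\nu_0$.

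The moments of $\sigma$ of order less than $2K$ vanish. We may therefore replace $\delta^{d-1}$ by $0$ for $d<2K$ in \eqref{eq:vdm} without changing the moments of $\psi$ up to order $J$. Now $\pi$ has mass $O(\delta^{2K-1})$, which is at most $\tau$ when $\delta=c_J\tau^{1/(2K-1)}$.

Let $\pi'$ be the measure on the two extreme atoms of $\nu_0$ with the same mass and mean as $\pi$. Use \eqref{eq:designs} with $\theta=1/2$ and $\rho=(\nu_0-\pi')/2$, which is nonnegative for large $k$. The designs have equal moments of orders $1,\ldots,J$, and their types are
\[
\bar\xi_0=\nu_0+\tfrac12(\pi-\pi'),\qquad\bar\xi_1=\nu_{1/2}+\tfrac12(\pi-\pi').
\]
The first satisfies the null. To see this, assign one subpopulation to each atom of $\nu_0$. The other cells have total pooled mass at most $\tau$, and each can be shared between the two extreme subpopulations. The second type converges to $\nu_{1/2}\notin\mathcal H_K$, which does not depend on $J$.

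Both designs have mass $O(1/\delta)$, so they can be realized on $[k]$ at a scale $M\asymp\delta k$. Lemma \ref{lem:wish}(a) shows that $n\gtrsim(\delta k)^{J/(J+1)}$ is necessary. As $J$ is arbitrary, the proof is complete. \qed

\subsection{Proof of Corollary \ref{cor:multi}}

A type lies in $\mathcal L_K$ if and only if it is supported in a $K$-dimensional linear subspace. The squared Euclidean distances to these subspaces form a compact family of quadratics, so Lemma \ref{lem:compact} gives the bound $O(k^{2/3})$. Lemma \ref{lem:hide} with $\nu_0=\delta_o$ and $J=1$ gives the matching lower bound.

A type lies in $\mathcal M_K$ if and only if it is supported in the convex hull of $K$ points of $\cS$. A two-dimensional subspace meets $\cS$ in a segment, a point or not at all, so $\mathcal M_2=\mathcal L_2$. For $K\ge3$, consider
\[
V=\{x\in\cS:x_1+x_2=x_3+x_4,\ x_{K+1}=\cdots=x_r\}.
\]
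This polytope has dimension $K-1$ and $K+1$ vertices, and $o$ lies in its relative interior. A type $\nu_1$ on $V$ that charges all the vertices is not in $\mathcal M_K$. Indeed, $K$ points of $\cS$ whose hull contained $V$ would lie in $V$, making it a simplex. For any $J$, let $\nu_0$ be uniform on a fine symmetric grid around $o$ inside a small simplex in $V$. Then $\nu_0\in\mathcal M_K$ and $Z_J(\supp\nu_0)=V$. Conclude as in case (3) of Theorem \ref{thm:two}. \qed

\section{Proofs of Theorem \ref{thm:sharp} and Corollary \ref{cor:cons}}\label{app:sharp}

Put $G=\min(n,k)$, so that $k^2/G\le k+k^2/n\le2k^2/G$. In parts (1) and (2), implied constants depend only on $K$, $L$ and $\alpha$. We again work in the untruncated Poisson model. Truncation cannot raise the level, and it costs at most $\alpha/4$ in power when $C_0$, and hence $m$, is large.

Ignore cells with $p(i)=q(i)=0$. The totals $N_i\sim\Poi(t_i)$ are independent. Given the totals, the block counts $Y_{i,l}\sim\Bin(\ell_i,\eta_i)$ are independent, where now
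\[
t_i=\frac{np(i)+mq(i)}2,\qquad\eta_i=\frac{mq(i)}{np(i)+mq(i)}.
\]
For a Poisson or binomial variable $X$, Bernstein's inequality gives
\begin{equation}\label{eq:bern}
\P\bigl(|X-\E X|>x\sqrt{1+\E X}\bigr)\le2e^{-x/3}\qquad(x\ge1).
\end{equation}
The definitions also give, for $c\in[0,B]$,
\begin{equation}\label{eq:env}
|s_{\ell,c}(y)|\le1,\qquad|s_{\ell,c}(0)|\le\ell B,\qquad\omega(N)\min(1,NB)^K\le2^K .
\end{equation}

\begin{lemma}\label{lem:score}
Let $\mu_\ell(\eta,c)=\E s_{\ell,c}(Y)$ for $Y\sim\Bin(\ell,\eta)$, where $\ell\ge1$, $\eta\in[0,1]$ and $c\in[0,B]$. Then $\mu_\ell(c,c)=0$ and
\[
|\mu_\ell(\eta,c)|\gtrsim\min\left\{1,\frac{\ell|\eta-c|}{\sqrt{1+\ell c}}\right\}.
\]
\end{lemma}

\begin{proof}
We have $\mu_\ell(\eta,c)=\E\operatorname{sign}(Y-Z)$ with $Z\sim\Bin(\ell,c)$ independent of $Y$, and this vanishes at $\eta=c$. Let $Y'\sim\Bin(\ell-1,\eta)$ and $Z'\sim\Bin(\ell-1,c)$ be independent. Write $Z$ as $Z'$ plus an independent Bernoulli variable. Then
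\[
\partial_\eta\mu_\ell(\eta,c)=\ell\,\P(Z-Y'\in\{0,1\})\ge\ell\,\P(Y'=Z')\ge0 .
\]
Suppose $|\eta-c|\le h:=\kappa\sqrt{1+\ell c}/\ell$, where $\kappa\le1$. Since $1-c\ge L/2$, the squared Hellinger distance between the two Bernoulli laws is at most $\min(h,h^2/c)+2h^2/L\lesssim\kappa/\ell$. For a small constant $\kappa$, the laws of $Y'$ and $Z'$ are therefore within $1/4$ in total variation.

By Chebyshev's inequality, a set $I$ of at most $5\sqrt{1+\ell c}$ integers has $\P(Z'\in I)\ge3/4$. The pointwise minimum of the two mass functions sums to at least $1/2$ over $I$. Cauchy--Schwarz now gives $\P(Y'=Z')\ge1/(20\sqrt{1+\ell c})$. Integrate the derivative from $c$ to $\eta$.
\end{proof}

\subsection{Proof of part (1)}

Under the null, there is $\bm c\in[0,B]^K$ such that every $\eta_i$ is a coordinate of $\bm c$. By \eqref{eq:bern}, applied given the totals, $\bm c$ is admissible with probability at least $1-\alpha/2$.

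Given the totals, the summands of $T(\bm c)$ are independent and have mean zero. They vanish when $N_i<2K$. By \eqref{eq:env}, each score has second moment at most $\min\{1,(\ell_iB)^2+\ell_iB\}\le\min(1,N_iB)$, and so each summand has variance at most $4^K$. Chebyshev's inequality gives $\P(T(\bm c)>2^K\sqrt{2H/\alpha})\le\alpha/2$. \qed

\subsection{Proof of part (2)}

For $\bm c\in[0,B]^K$, put
\[
\delta_i=\min_a|\eta_i-c_a|,\qquad\sigma_i^2=1+B(t_i+b),\qquad x_i=\frac{t_i\delta_i}{\sqrt{B(t_i+b)}},\qquad M(\bm c)=\E T(\bm c).
\]

\emph{Step 1: separation.} Let $g_a=nc_a/\{m(1-c_a)\}$, which lies in $[0,1/L]$, and let $d=\sum_i\min_a|q(i)-g_ap(i)|$. The vector attaining these minima has total mass within $d$ of $1$. We can bring its mass to $1$ by scaling it down or by mixing it with $p/L$. This moves it by at most $d$ and gives a member of $\mathcal F_K(p)$. Hence $d\ge\eps/2$.

Since $t_i|\eta_i-c_a|=\frac12m(1-c_a)|q(i)-g_ap(i)|$, it follows that $\sum_it_i\delta_i\gtrsim m\eps$. By Cauchy--Schwarz and $B\asymp m/n$,
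\begin{equation}\label{eq:sep}
\sum_ix_i^2\gtrsim\frac{m^2\eps^2}{B(n+k)}\asymp\frac{m\eps^2G}k\ge C_0\,k^{1-1/K}G^{1/(2K)}.
\end{equation}

\emph{Step 2: admissibility.} By \eqref{eq:bern}, outside an event of probability $\alpha/4$, every cell satisfies
\[
|Y_i-t_i\eta_i|\le2\Lambda\sqrt{1+t_i\eta_i},\qquad|N_i-t_i|\le2\Lambda\sqrt{1+t_i}.
\]
Then $1+BN_i\lesssim\Lambda\sigma_i^2$. Let $\bm c$ be admissible, let $c_a$ meet the condition in cell $i$, and put $y=t_i|\eta_i-c_a|$. The triangle inequality gives
\[
y\le|Y_i-t_i\eta_i|+|Y_i-c_aN_i|+B|N_i-t_i|\lesssim\Lambda\sqrt{\sigma_i^2+y}+\Lambda^{3/2}\sigma_i .
\]
Outside the exceptional event, every admissible $\bm c$ therefore satisfies the deterministic condition
\begin{equation}\label{eq:adm}
t_i\delta_i\le C\Lambda^2\sigma_i\quad\text{for all }i.
\end{equation}

\emph{Step 3: the mean.} By Lemma \ref{lem:score}, given $N_i=N\ge2K$, the $i$th summand of $T(\bm c)$ has mean
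\[
\omega(N)\prod_a\mu_{\ell_i}(\eta_i,c_a)^2\gtrsim\min\left\{\omega(N),\left(\frac{N^2\delta_i^2}{B(N+b)}\right)^K\right\}.
\]
If $t_i\ge1$, then $\max(2K,t_i/2)\le N_i\le4Kt_i$ with probability bounded below. If $t_i<1$, then $\P(N_i=2K)\gtrsim t_i^{2K}$, and on that event the right side is of order $\{\delta_i^2/(Bb)\}^K$. Together these give
\[
M(\bm c)\gtrsim\Sigma:=\sum_i\min\{\omega(t_i),x_i^{2K}\}.
\]
By H\"older's inequality, the cells with $x_i^{2K}\le\omega(t_i)$ contribute at most $k^{1-1/K}\Sigma^{1/K}$ to $\sum_ix_i^2$. Under \eqref{eq:adm}, each other cell has
\[
x_i^2=\omega(t_i)^{1/K}(t_i\delta_i/\sigma_i)^2\lesssim\Lambda^4\omega(t_i),
\]
so these cells contribute $O(\Lambda^4\Sigma)$. Comparing with \eqref{eq:sep}, either $\Sigma\gtrsim C_0^K\sqrt G$ or
\[
\Sigma\gtrsim C_0\,k^{1-1/K}G^{1/(2K)}\Lambda^{-4}\ge C_0\sqrt G\,k^{1/4}\Lambda^{-4}\gtrsim C_0\sqrt G .
\]
Here we used $G\le k$ and $K\ge2$. Thus $M(\bm c)\gtrsim C_0\sqrt G$ whenever \eqref{eq:adm} holds.

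\emph{Step 4: fluctuations.} Let $V_{il}=\min(1,\ell_iB)+\mathbb I\{Y_{i,l}\ge1\}$ and $U_i=\omega(N_i)\prod_lV_{il}$. By \eqref{eq:env}, the $i$th summand of $T(\bm c)$ is $U_i$ times a product of $2K$ functions with values in $[-1,1]$. Each of these is a monotone function of one coordinate of $\bm c$. We claim that
\begin{equation}\label{eq:max}
\E\sup_{\bm c}|T(\bm c)-M(\bm c)|\lesssim\Bigl(\sum_i\E U_i^2\Bigr)^{1/2}.
\end{equation}
Symmetrize with Rademacher signs $e_i$ and condition on the data. A number $u\in[-1,1]$ is the mean of $2\mathbb I\{u>\zeta\}-1$ for $\zeta$ uniform on $[-1,1]$. Using independent copies of $\zeta$ and Jensen's inequality, we may replace each factor by a monotone function with values $\pm1$. On any $s$ cells, the products $h_{\bm c}(i)$ of these functions take at most $(2s+1)^K$ patterns. Their VC dimension is thus bounded in terms of $K$. For such a class, Dudley's entropy bound gives
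\[
\E_e\sup_{\bm c}\Bigl|\sum_ie_iU_ih_{\bm c}(i)\Bigr|\lesssim\Bigl(\sum_iU_i^2\Bigr)^{1/2}
\]
\citep[Corollary 2.2.8 and Theorem 2.6.4]{vw}. This proves \eqref{eq:max}.

Next,
\[
\E[U_i^2\mid N_i]\lesssim\omega(N_i)^2\min\{1,N_i\max(B,\eta_i)\}^{2K}\,\mathbb I\{N_i\ge2K\}.
\]
By \eqref{eq:env}, the cells with $\eta_i\le2B$ contribute $O(\E H)=O(G)$ to $\sum_i\E U_i^2$. If $\eta_i>2B$ and $N_i\ge2K$, Lemma \ref{lem:score} gives $|\mu_{\ell_i}(\eta_i,c)|\gtrsim\min(1,N_i\eta_i)$ for every $c\in[0,B]$. So these cells contribute $O(\omega(0)\inf_{\bm c}M(\bm c))$. Finally, $Bb\asymp m/G$ and $m\ge G^{1-1/(2K)}$ for $C_0\ge4$, whence $\omega(0)\lesssim\sqrt G$.

By \eqref{eq:max} and Markov's inequality, with probability at least $1-\alpha/4$, every $\bm c$ satisfies
\[
T(\bm c)\ge M(\bm c)-C\bigl(G+\sqrt G\,M(\bm c)\bigr)^{1/2}\ge\tfrac12M(\bm c)-C'\sqrt G .
\]
We have $H\le G$ unless a sample runs out. For large $C_0$, Steps 2 and 3 now show that with probability at least $1-3\alpha/4$ every admissible $\bm c$ has $T(\bm c)>2^K\sqrt{2H/\alpha}$ and the test rejects. \qed

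\subsection{Proof of part (3)}

Let $\varsigma_0$ and $\varsigma_1$ be the laws of $Z-1$ for $Z\sim\Bin(2K,1/2)$, conditioned on $Z$ being odd and even respectively. They have $K$ and $K+1$ atoms, and $0$ is an atom of $\varsigma_0$. Integration against $\varsigma=\varsigma_1-\varsigma_0$ is a constant multiple of a finite difference of order $2K$.

Put $a=A\eps$, where $A=A(K)$ is a large constant. Under hypothesis $h\in\{0,1\}$, draw unnormalized cell masses independently:
\[
(\tilde p_i,\tilde q_i)=
\begin{cases}
(1/G,\ 1/G)&\text{with probability }G/(2k),\\
(1/k,\ (1+a\theta_i)/k),\quad\theta_i\sim\varsigma_h,&\text{otherwise.}
\end{cases}
\]
Call these cells heavy and light, and let $p,q$ be the normalized vectors. Choose $\eps_0$ so that $(1+2Ka)/(1-a)\le\min(2,1/L)$. Then $q\in\mathcal F_K(p)$ always holds under $h=0$.

We have $|\tilde p|\ge1$, $|\tilde q|\ge1/2$ and $\E|\tilde q|\le3$. For $k\ge k_0$, with probability at least $0.98$, we have $|\tilde q|\le300$ and each atom of $\varsigma_h$ occurs in at least $4^{-K}k/2$ light cells. Under $h=1$ the light cells then exhibit $K+1$ ratios $q(i)/p(i)$, with spacing $2a|\tilde p|/|\tilde q|$. Any $K$ numbers miss one of them by at least half this spacing. The distance from $q$ to $\mathcal F_K(p)$ is thus at least $4^{-K}a/600$, which exceeds $\eps$ for large $A$.

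Observe independent Poisson counts with means $C_1n\tilde p_i$ and $C_1m\tilde q_i$. For a large absolute constant $C_1$, they supply at least $n$ and $m$ observations from $p$ and $q$ with probability at least $0.99$. It suffices to show that the two laws of the counts are within $0.05$ in total variation.

Put $(x,y)=C_1(n,m)/G$ and $(x',y')=C_1(n,m)/k$. Let $P_h$ be the law of the counts in one cell. It dominates $G/(2k)$ times the heavy law $\Poi(x)\otimes\Poi(y)$. We use the identity
\[
\sum_{l\ge0}\frac{\Poi(u)(l)\,\Poi(u')(l)}{\Poi(y)(l)}=\exp\frac{(u-y)(u'-y)}y .
\]
With $u_0=(y'-y)/\sqrt y$ and $z=ay'/\sqrt y$, it yields
\[
\chi^2(P_1\|P_0)\le\frac{2k}G\,e^{(x'-x)^2/x}\iint e^{(u_0+z\theta)(u_0+z\theta')}\,d\varsigma(\theta)\,d\varsigma(\theta').
\]
If $G=k$, then $x'=x$ and $u_0=0$. If $G=n$, then $x'\le x\le C_1$ and $y'\le y\le C_1$. In both cases $(x'-x)^2/x$ and $u_0$ are bounded. Moreover,
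\[
z^2=C_1a^2mG/k^2\le2C_1A^2c_0\,(k^2/G)^{-1/(2K)}\le1
\]
for small $c_0$. The double integral is a finite difference, of order $2K$ and step $z$ in each variable, of $e^{uu'}$ on a bounded set. It is therefore $O(z^{4K})$, and
\[
k\,\chi^2(P_1\|P_0)\le C_K\frac{k^2}Gz^{4K}\le C_K'\,c_0^{2K}.
\]
The cells are independent, so the total variation distance is at most $0.05$ when $c_0$ is small. \qed

\subsection{Proof of Corollary \ref{cor:cons}}

Let $f_{\bm X},f_{\bm Y}$ be the densities with respect to $\mu=(F_{\bm X}+F_{\bm Y})/2$, and let
\[
d=\min_{g\in[0,1/L]^K}\int\min_a|f_{\bm Y}-g_af_{\bm X}|\,d\mu .
\]
The minimum is attained, so $d>0$ when $F_{\bm Y}\notin\mathcal F_K(F_{\bm X})$. The quantity $d$ is Lipschitz in the two densities with respect to $L_1(\mu)$. By martingale convergence, the cell averages of the densities converge in $L_1(\mu)$. Hence the discretized $q$ is eventually at distance at least $d/2$ from $\mathcal F_K(p)$. Since $k\le m\le n$, we have $m^*=o(m)$ for $\eps=d/2$.

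In the proof of part (2), the exceptional probabilities can be made smaller than any given number while the test itself is unchanged. It suffices to enlarge $C_0$, the multiplier of $\Lambda$ in Step 2 and the constant in Markov's inequality in Step 4. The power therefore tends to one. \qed

\end{document}
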